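# The optimal trade-off between recovery threshold and numerical stability in coded computing

Claude

*Autonomous unpublished manuscript*

**Abstract.** MatDot codes compute a matrix product, split into $m$ blocks, from any $2m-1$ of $P$ workers. Over the reals they are numerically unstable, and the guarantees for their stabilized versions are exponential in the number of stragglers. We determine the optimal stability of linear schemes with a constant fraction of redundant workers. At recovery threshold $2m-1+t$, the least possible error amplification is
$$\exp\Theta\!\left(\frac{m\log(t+2)}{t+1}\right).$$
Thus every scheme with the optimal threshold is exponentially unstable, while threshold $(2+\varepsilon)m$ allows polynomial amplification against a linear number of adversarial stragglers. Our codes are real algebraic-geometry codes on Riemann surfaces built from expander graphs. They also give a stable form of Lagrange coded computing in every degree. The converse uses a Bogolyubov-type lemma for products of subspaces.

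## 1. Introduction

### 1.1 The problem

We want to compute $AB=\sum_{j=1}^m A_jB_j$ with $P$ workers. Worker $i$ multiplies $\sum_j a_{ij}A_j$ by $\sum_j b_{ij}B_j$, and any $K$ answers must suffice.

Let $\mathbb F\in\{\mathbb R,\mathbb C\}$ and write $x\cdot y=\sum_jx_jy_j$. An **$(m,P,K)$-scheme** is a list of vectors $a_i,b_i\in\mathbb F^m$, $i\in[P]$, such that every $K$-set $S\subseteq[P]$ has a *decoder* $(d_i)_{i\in S}$ satisfying
$$x\cdot y=\sum_{i\in S}d_i\,(a_i\cdot x)(b_i\cdot y)\qquad(x,y\in\mathbb F^m).\tag{1}$$
The scheme tolerates $s=P-K$ stragglers. Its **amplification** is
$$\kappa=\max_{|S|=K}\ \min_{d\text{ satisfying (1)}}\ \sum_{i\in S}|d_i|\,\|a_i\|_2\|b_i\|_2 .$$
Let $\kappa_{\mathbb F}(m,P,K)$ be the infimum of $\kappa$ over all schemes.

For inputs of Frobenius norm at most 1, the answer of worker $i$ has norm at most $\|a_i\|_2\|b_i\|_2$. If each answer has error up to $\epsilon$ times this scale, the worst decoded error is $\kappa\epsilon$. So $\log_2\kappa$ is the number of bits of precision lost. Taking the trace in (1) gives
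$$\kappa\ge m.\tag{2}$$

### 1.2 Previous results

MatDot codes [2] attain $K=2m-1$, which is optimal [3]. Lagrange coded computing [4] evaluates a degree-$d$ polynomial on $m$ inputs with threshold $d(m-1)+1$. Both rely on polynomial interpolation.

Fahim and Cadambe [1] identified numerical instability as a main obstacle to scaling these methods. Using Chebyshev polynomials, they obtained decoding matrices with condition number $O(P^{2s})$. Ramamoorthy and Tang [5] improved this to $O(P^{s+5.5})$, a bound also used in analog Lagrange coding [6]. When $s$ is proportional to $m$, all published guarantees known to us for these two problems are at least exponential in $m$.

The known lower bounds concern particular constructions: Vandermonde systems [7], and the approximate MatDot codes of [8], analysed in [9]. They leave open whether the instability belongs to polynomial codes or to the problem itself.

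Algebraic curves have long been used for multiplication over finite fields [10], and more recently for coded matrix multiplication over those fields [11, 12]. An extension to $\mathbb R$ and $\mathbb C$ is proposed as future work in [12].

### 1.3 New results

**Theorem 1 (optimal trade-off).** For every $\delta\in(0,1/3)$ there are $c_\delta,C_\delta>0$ with the following property. If $m\ge2$, $(2+\delta)m\le P\le m/\delta$ and $0\le t\le P-2m+1$, then for both $\mathbb F=\mathbb R$ and $\mathbb F=\mathbb C$,
$$c_\delta\,\frac{m\log(t+2)}{t+1}\ \le\ \log\kappa_{\mathbb F}(m,P,2m-1+t)\ \le\ C_\delta\,\frac{m\log(t+2)}{t+1}.$$

In this range of $P$, it follows that:

- At threshold $2m-1$, every linear scheme has exponential amplification.
- Subexponential amplification is possible if and only if $t\to\infty$.
- Polynomial amplification is possible if and only if $t=\Omega(m)$.

The upper bound comes from a general construction. Throughout, $C$ denotes an absolute constant whose value may change.

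**Theorem 2 (stable Lagrange coded computing).** Let $d,m\ge1$, let $n\ge2$ be even, and put $k=\lceil m/n\rceil$ and
$$K=dn(k+2)+1\ \le\ d(m-1)+1+3dn .$$
For every $P\ge K$ there is a matrix $G\in\mathbb R^{P\times m}$ whose rows have $\ell^1$-norm at most $2(1+\log k)$ and which has the following property. For every $K$-set $S\subseteq[P]$ there is $W\in\mathbb R^{m\times S}$, with rows of $\ell^1$-norm at most $n^{CP/n}$, such that
$$f(Z_j)=\sum_{i\in S}W_{ji}\,f\Big(\sum_{l=1}^mG_{il}Z_l\Big)\qquad(j\in[m])$$
for every real polynomial map $f$ of degree at most $d$ and all inputs $Z_1,\dots,Z_m$.

For $P\le\lambda m$, taking $n$ close to $\varepsilon m/3$ gives threshold at most $(1+\varepsilon)dm$ and decoder norm $m^{O(\lambda/\varepsilon)}$. Each worker evaluates $f$ once, in real arithmetic.

Theorem 2 also covers a general $m_1\times m_2\times m_3$ block partition of a matrix product, viewed as a batch of $R=m_1m_2m_3$ products. For $P=O(R)$ it gives threshold $(2+\varepsilon)R$ with polynomial amplification. The corresponding scheme in [5] has threshold $2R-1$ and condition number bound $O(P^{s+5.5})$.

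The idea of the construction is that the growth of a holomorphic function is governed by a logarithmic potential. For polynomials, the relevant potential can oscillate by an amount of order $P$. On a surface made of $n$ spheres joined along an expander, it oscillates by only $O((P/n)\log n)$. The genus, about $n/2$, is what we pay in the threshold.

Sections 2 and 3 prove Theorem 2. Section 4 proves the converse, and Section 5 deduces Theorem 1.

## 2. Expander surfaces and their functions

### 2.1 The surface

For every even $n$ there is a 3-regular bipartite multigraph on $n$ vertices whose second largest adjacency eigenvalue is at most $2\sqrt2$ [13]. Fix one. Every real function $g$ on its vertices, with mean $\bar g$, satisfies
$$(3-2\sqrt2)\sum_v(g_v-\bar g)^2\le\sum_{\text{edges }vw}(g_v-g_w)^2.\tag{3}$$
Split the edges into three perfect matchings, with colours $\alpha=1,2,3$ and permutation matrices $\sigma_\alpha$.

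Put $\rho=3/5$, $c_\alpha=10\alpha$, $I_\alpha=[c_\alpha-\rho,c_\alpha+\rho]$ and $\mathbb D_\alpha=\{|z-c_\alpha|<1\}$. Let
$$r_\alpha(z)=\sqrt{1-\rho^2/(z-c_\alpha)^2}$$
be the branch on $\widehat{\mathbb C}\setminus I_\alpha$ with $r_\alpha(\infty)=1$.

For each vertex $v$, take a *sheet*: a copy of $\widehat{\mathbb C}\setminus(I_1\cup I_2\cup I_3)$, with points written $(z,v)$. For each edge $vw$ of colour $\alpha$, with $v$ in the left class, take a *tube*
$$\{(z,\zeta)\in\mathbb D_\alpha\times\mathbb C:\ \zeta^2=(z-c_\alpha)^2-\rho^2\}.$$
For $z\notin I_\alpha$, identify the tube point with $\zeta=(z-c_\alpha)r_\alpha(z)$ with $(z,v)$. Identify the point with the opposite value of $\zeta$ with $(z,w)$.

The result is a compact connected Riemann surface $X_n$. Mapping left sheets, right sheets and coloured tubes to their counterparts for $n=2$ gives an unramified covering $X_n\to X_2$ of degree $n/2$. Here $X_2$ is a fixed surface of genus two. Fix a smooth conformal metric on $X_2$ and pull it back to $X_n$.

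Let $\mathcal L(D)$ be the space of meromorphic functions on $X_n$ whose only poles are at the points $(\infty,v)$ and have order at most $D$. Then $\mathcal L(D)\mathcal L(D')\subseteq\mathcal L(D+D')$. We identify a function $F$ with the vector $(F_v(z))_v$ of its restrictions to the sheets.

### 2.2 Explicit functions

Let $\omega(z)=\prod_\alpha(z-c_\alpha)$. In this subsection, the norm of a matrix is the largest $\ell^1$-norm of its rows.

**Lemma 3.** There is a holomorphic $n\times n$ matrix function $E$ on $\widehat{\mathbb C}\setminus\bigcup_\alpha I_\alpha$ such that:

1. For $x\in[-1,1]$, $E(x)$ is real and $\|E(x)-I\|\le1/10$.
2. For every $\mathbb C^n$-valued polynomial $p$ of degree less than $k$, we have $\omega Ep\in\mathcal L(k+2)$.

*Proof.* We solve a Riemann–Hilbert problem by the standard small-norm iteration. Put $\Pi_\alpha=(I-\sigma_\alpha)/2$ and $J_\alpha=(r_\alpha-1)\Pi_\alpha$. Give a matrix Laurent series in $z-c_\alpha$ the norm equal to the sum of the norms of its coefficients. This norm is submultiplicative, and
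$$\|J_\alpha\|\le1-\sqrt{1-\rho^2}=1/5 .$$
Write $[\cdot]_-$ and $[\cdot]_+$ for the parts with negative and nonnegative exponents. We seek power series $H_\alpha$ in $z-c_\alpha$ with
$$H_\alpha=I+\sum_{\gamma\ne\alpha}[J_\gamma H_\gamma]_--[J_\alpha H_\alpha]_+ ,\tag{4}$$
where the terms with $\gamma\neq\alpha$ are re-expanded at $c_\alpha$.

For $j\ge1$, the expansion of $(z-c_\gamma)^{-j}$ at $c_\alpha$ has norm at most $9^{-j}$. So, in the norm $\max_\alpha\|H_\alpha\|$, the right side of (4) is a contraction with constant at most $\frac15(1+\frac29)<\frac14$. Its fixed point has real coefficients and satisfies $\|H_\alpha\|\le4/3$.

Outside the discs $\mathbb D_\alpha$, define $E=I+\sum_\alpha[J_\alpha H_\alpha]_-$. On $[-1,1]$ it is real, and $\|E-I\|\le3\cdot\frac19\cdot\frac15\cdot\frac43<\frac1{10}$.

By (4), $E=(I+J_\alpha)H_\alpha$ on $\partial\mathbb D_\alpha$. By Morera's theorem, this formula continues $E$ holomorphically to $\mathbb D_\alpha\setminus I_\alpha$. There,
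$$\omega Ep=(I-\Pi_\alpha)g_1+(z-c_\alpha)r_\alpha\,\Pi_\alpha g_2$$
with $g_1,g_2$ holomorphic on $\mathbb D_\alpha$. At the two ends of an edge of colour $\alpha$, the coordinates of $(I-\Pi_\alpha)g_1$ are equal and those of $\Pi_\alpha g_2$ are opposite. So on each tube $\omega Ep$ has the form $h_1(z)+\zeta h_2(z)$ with $h_1,h_2$ holomorphic. At infinity it is $O(|z|^{k+2})$. ∎

### 2.3 Potentials have logarithmic oscillation

The first step below is the usual transfer of a spectral gap from graphs to surfaces, as in Buser and Brooks [15].

**Lemma 4.** If $\varphi:X_n\to\mathbb R$ is smooth and $|\Delta\varphi|\le1$, then $\max\varphi-\min\varphi\le C\log n$.

*Proof.* We first show that every smooth real $\psi$, with mean $\bar\psi$, satisfies
$$\|\psi-\bar\psi\|_{L^2}\le C\|\nabla\psi\|_{L^2}.\tag{5}$$
Let $\psi_v$ be the mean of $\psi$ on sheet $v$. For an edge $e=vw$, let $Y_e$ be the union of its tube and its two sheets. Each $Y_e$ is isometric to the interior of one of three fixed compact connected surfaces with smooth boundary. Their Poincaré inequalities give
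$$(\psi_v-\psi_w)^2+\int_{\text{sheet }v}(\psi-\psi_v)^2+\int_{\text{sheet }w}(\psi-\psi_w)^2\le C\int_{Y_e}|\nabla\psi|^2 .$$
Each sheet lies in three of the $Y_e$, and the sheets cover $X_n$ up to measure zero. Summing over $e$ and using (3) proves (5).

Now normalize $\varphi$ to have median zero, and put $\psi=e^{\lambda\varphi/2}$ with $\lambda>0$. Integration by parts gives
$$\int|\nabla\psi|^2=-\frac\lambda4\int e^{\lambda\varphi}\Delta\varphi\le\frac\lambda4\int\psi^2 .$$
By (5), for a small absolute constant $\lambda$ we have $\|\psi-\bar\psi\|_{L^2}\le\frac15\|\psi\|_{L^2}$.

Let $V\le Cn$ be the area of $X_n$. Since $\psi\le1$ on at least half of the area, $(\bar\psi-1)\sqrt{V/2}\le\|\psi-\bar\psi\|_{L^2}$. Hence
$$\|\psi\|_{L^2}\le\sqrt V+\tfrac{1+\sqrt2}5\|\psi\|_{L^2},\qquad\text{so}\qquad\int e^{\lambda\varphi}\le4V.$$

Because $X_n$ covers $X_2$, every point $p$ is the centre of a conformal coordinate disc $B$ of fixed radius on which the metric is uniformly comparable to the Euclidean one. On $B$, the function $\varphi+C|z|^2$ is subharmonic. The mean value inequality and Jensen's inequality give
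$$\varphi(p)\le C+\operatorname{avg}_B\varphi\le C+\lambda^{-1}\log\operatorname{avg}_Be^{\lambda\varphi}\le C\log n .$$
The same argument applies to $-\varphi$. ∎

## 3. Stable recovery from arbitrary samples

Fix $q\ge1$ and put $x_i=i/q$ for $i\in[q]$. If $R$ is the Lagrange interpolant of values of modulus at most 1 on any subset of these nodes, then
$$|R(z)|\le60^q\qquad(|z|\le3).\tag{6}$$
Indeed, each Lagrange basis polynomial has numerator at most $4^q$ in modulus. Its denominator is at least $(a!/q^a)(b!/q^b)\ge e^{-2q}$, where $a$ and $b$ count the chosen nodes on either side of its own node. Finally, $q(4e^2)^q\le60^q$.

A nonzero element of $\mathcal L(D)$ has at most $nD$ zeros. The next theorem makes this quantitative, with no assumption on how the samples are distributed among the sheets.

**Theorem 5.** Let $S$ consist of any $nD+1$ of the points $(x_i,v)$. Every $F\in\mathcal L(D)$ satisfies
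$$\max_v\max_{|z|\le2}|F_v(z)|\le n^{Cq}\max_S|F| .$$

*Proof.* We may assume that $F\not\equiv0$ and $|F|\le1$ on $S$. Note that $D<q$. Put $N_v(z)=\prod_{(x_i,v)\in S}(z-x_i)$.

*Step 1: a comparison potential.* Fix smooth cutoffs $\chi,\chi_\infty$ with values in $[0,1]$. Take $\chi=1$ on $|z|\le3$ and $\chi=0$ on $|z|\ge4$. Take $\chi_\infty=0$ on $|z|\le40$ and $\chi_\infty=1$ on $|z|\ge41$. Define
$$u_0=\chi\log|N_v|+D\chi_\infty\log|z|$$
on sheet $v$, and $u_0=0$ on the tubes. As measures on $X_n$,
$$\Delta u_0=2\pi\sum_{p\in S}\delta_p-2\pi D\sum_v\delta_{(\infty,v)}+\nu .$$
Here $\nu$ is supported on the annuli $3\le|z|\le4$ and $40\le|z|\le41$. It has smooth density $O(q)$, since $\log|N_v|$ and its gradient are $O(q)$ on the first annulus. The total mass of $\Delta u_0$ is zero, so $\nu$ has mass $-2\pi$.

Let $dA$ be Euclidean area in $z$, and choose $\beta>0$ with $\beta\int\chi\,dA=2\pi$. Let $\mu$ be the measure equal to $(\beta/n)\chi\,dA$ on every sheet. Then $\nu+\mu$ has mass zero, so there is a smooth $\varphi$ with $\Delta\varphi=-\nu-\mu$. By Lemma 4 we can choose it with $|\varphi|\le Cq\log n$.

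Put $\Omega=|F|e^{-u_0-\varphi}$. This function is continuous on $X_n\setminus S$, including at infinity, where $F/z^D$ is holomorphic. Since $\mu\ge0$, the function $\log\Omega$ is subharmonic there.

Remove the disc $|z|<2$ from every sheet. The maximum $M$ of $\Omega$ on what remains is attained on the boundary, say on the circle $|z|=2$ of sheet $v$.

*Step 2: bounding $M$.* On the disc $|z|\le3$ of that sheet, $\varphi=h-\epsilon|z|^2$, where $h$ is harmonic and $\epsilon=\beta/(4n)$. Therefore
$$|F_v/N_v|\,e^{-h}=\Omega\,e^{-\epsilon|z|^2}.$$
This quantity equals $Me^{-4\epsilon}$ somewhere on $|z|=2$, and is at most $Me^{-9\epsilon}$ on $|z|=3$.

Let $R$ interpolate $F_v$ at the zeros of $N_v$, with $R=0$ if there are none. Since $|N_v|\ge1$ for $|z|\ge2$, (6) gives
$$\Xi:=\max_{2\le|z|\le3}|R/N_v|\,e^{-h}\le n^{Cq}.$$
The function $|(F_v-R)/N_v|\,e^{-h}$ is the modulus of a holomorphic function on the disc. The maximum principle yields
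$$Me^{-4\epsilon}-\Xi\le Me^{-9\epsilon}+\Xi .$$
Thus $M\le Cn\,\Xi\le n^{Cq}$.

On every sheet $w$, we now have $|F_w|\le M\,3^qe^{\max|\varphi|}\le n^{Cq}$ on $|z|=2$. The same bound holds inside that circle. ∎

**Proof of Theorem 2.** Put $q=\lceil P/n\rceil\le2P/n$, and assign distinct points $(x_i,v)$ to the $P$ workers.

Let $y_1,\dots,y_k$ be the zeros of the Chebyshev polynomial $T_k$, with Lagrange basis $\ell_1,\dots,\ell_k$. The classical bound on their Lebesgue constant [16] gives $\sum_j|\ell_j(x)|\le1+\log k$ on $[-1,1]$.

Pad the inputs with zeros and arrange them in $k$ columns $\mathbf Z_1,\dots,\mathbf Z_k$ of length $n$. Define
$$F(z)=\sum_{j=1}^k\ell_j(z)\,\frac{\omega(z)}{\omega(y_j)}\,E(z)E(y_j)^{-1}\,\mathbf Z_j .\tag{7}$$
The worker at $(x_i,v)$ receives $F_v(x_i)$. This defines the real matrix $G$. On $[-1,1]$ we have $|\omega(x)/\omega(y)|<3/2$, and $\|E(x)E(y)^{-1}\|\le11/9$ by Lemma 3. So the rows of $G$ have $\ell^1$-norm at most $2(1+\log k)$.

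The values $F_v(y_j)$ are the inputs. By Lemma 3, each scalar component of $F$ lies in $\mathcal L(k+2)$. Hence each component of $f\circ F$ lies in $\mathcal L(D)$ with $D=d(k+2)$, and $nD+1=K$.

Consider the real vector space of functions in $\mathcal L(D)$ that are real on $[-1,1]$ in every sheet. By Theorem 5, restriction to $S$ embeds it in $(\mathbb R^S,\|\cdot\|_\infty)$. On the image, evaluation at $(y_j,v)$ has norm at most $n^{Cq}$. A Hahn–Banach extension to $\mathbb R^S$ is the required row of $W$. ∎

The encoder is constructive. The graph can be found in polynomial time [14], and iteration of (4) converges geometrically. For matrix products, an optimal decoder is the solution of a linear program with constraints (1).

## 4. The converse

Real schemes are complex schemes, so we work over $\mathbb C$. We first treat the case of many workers.

**Proposition 6.** Let $t\ge0$ and $P\ge100m$. Put $r=t+100$ and $L=\lfloor10^{-12}m/r\rfloor$. Every $(m,P,2m-1+t)$-scheme has
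$$\kappa\ge\frac{r^{L/4}}{80m}.$$

The proof shows that a small threshold forces the space of answers to contain multiples of $L$-th powers from an $r$-dimensional space of functions. Such a space contains functions with peaks about $\sqrt r$ times their typical size. Their $L$-th powers are almost invisible to a suitable set of $K$ workers.

### 4.1 Three lemmas on subspaces

Regard $\mathbb C^U$ as an algebra under coordinatewise multiplication. For subspaces $V,W$, let $VW$ be the span of all products $vw$.

The first lemma is the linear form of Petridis's lemma [17]; compare Lecouvey [18].

**Lemma 7.** Suppose that $\Psi\ne0$ and $\dim Q\Psi\le\alpha\dim\Psi$. There is a nonzero subspace $Z\subseteq\Psi$ such that $\dim Q^jZV\le\alpha^j\dim ZV$ for every subspace $V$ and every $j\ge1$.

*Proof.* Choose a nonzero $Z\subseteq\Psi$ minimizing $\alpha_0=\dim QZ/\dim Z$. Then $\alpha_0\le\alpha$. We prove $\dim QZV\le\alpha_0\dim ZV$ by induction on $\dim V$.

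Write $V=V'+\mathbb Cv$ and put $Z'=\{z\in Z:zv\in ZV'\}$. Then $\dim ZV-\dim ZV'=\dim Z-\dim Z'$. Since $QZ'v\subseteq QZV'$,
$$\dim QZV-\dim QZV'\le\dim QZ-\dim QZ'\le\alpha_0(\dim Z-\dim Z').$$
This completes the induction. Apply the result to $V,QV,\dots,Q^{j-1}V$. ∎

The second lemma is of Bogolyubov type: it turns approximate invariance of two spaces into an exact inclusion in their product. It uses Flanders's maximal-rank argument [19].

**Lemma 8.** Suppose that $1\in Q$, $\dim QV\le\dim V+e$ and $\dim QW\le\dim W+e$. There are subspaces $V_0\subseteq V$ and $W_0\subseteq W$, each of codimension at most $e$, with $QV_0W_0\subseteq VW$.

*Proof.* Each linear functional $\phi$ annihilating $VW$ defines a bilinear form $(u,w)\mapsto\phi(uw)$ on $QV\times W$. Choose $\phi_0$ for which this form has the largest rank, and call that rank $h$. Put
$$V_0=\{v\in V:\phi_0(vQW)=0\},\qquad W_0=\{w\in W:\phi_0(QVw)=0\}.$$
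Because $\phi_0(VW)=0$, each space is cut out by at most $e$ linear conditions.

Choose $u_1,\dots,u_h\in QV$ and $w_1,\dots,w_h\in W$ with $\phi_0(u_iw_j)=\delta_{ij}$. Take any $u_0\in QV_0$ and $w_0\in W_0$. They lie in the left and right kernels of the form of $\phi_0$. So for any $\phi$ annihilating $VW$,
$$\det\big((\phi_0+\epsilon\phi)(u_iw_j)\big)_{i,j=0}^h=\epsilon\,\phi(u_0w_0)+O(\epsilon^2).$$
By maximality of $h$, the determinant vanishes for all $\epsilon$. Hence $\phi(u_0w_0)=0$ for every such $\phi$, and $u_0w_0\in VW$. ∎

The third lemma is an approximate form of the radial isotropic position of Barthe and Forster [20]. Hermitian inner products are linear in the first variable.

**Lemma 9.** Let $V\subseteq\mathbb C^U$ have dimension $k\ge1$, where $|U|\ge K$. Suppose that every nonzero element of $V$ has fewer than $K$ zeros. Then there are a set $U'\subseteq U$ with $|U\setminus U'|<K$, weights $\mu_i>0$, unit vectors $p_i\in\mathbb C^k$, and a linear isomorphism $\xi\mapsto f_\xi$ from $\mathbb C^k$ to $V$, such that
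$$f_\xi(i)=\mu_i\langle\xi,p_i\rangle\quad(i\in U'),\qquad\sum_{i\in U'}|\langle\xi,p_i\rangle|^2\le\frac{2|U|}k\|\xi\|_2^2 .$$

*Proof.* Write the elements of $V$ as $i\mapsto\langle\xi,w_i\rangle$. Any $K$ of the $w_i$ span $\mathbb C^k$. Remove disjoint bases until fewer than $K$ vectors remain. Let $U'$ index the union of these bases, and let $N$ be their number, so that $1\le N\le|U|/k$.

By Hadamard's inequality, applied to each basis,
$$\Theta(M)=N\log|\det M|-\sum_{i\in U'}\log\|Mw_i\|_2$$
is bounded above on $GL_k(\mathbb C)$. Choose $M$ within $1/10$ of the supremum. Put $\mu_i=\|Mw_i\|_2$, $p_i=Mw_i/\mu_i$ and $f_\xi(i)=\langle\xi,Mw_i\rangle$.

For a unit vector $\xi$, let $R$ multiply $\xi$ by $2^{-1/2}$ and fix $\xi^\perp$. Then
$$\frac1{10}\ge\Theta(RM)-\Theta(M)=-\frac N2\log2-\frac12\sum_{i\in U'}\log\Big(1-\tfrac12|\langle\xi,p_i\rangle|^2\Big).$$
Therefore $\sum_i|\langle\xi,p_i\rangle|^2\le2N\log2+\frac25\le2N$. ∎

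### 4.2 Proof of Proposition 6

Put $\eta=10^{-3}$ and $K=2m-1+t$. If $L=0$, the claim follows from (2). So assume $r\le\eta^4m$. Then $K\le2m+r\le3m$.

Delete workers until $P=100m$. Replace any zero encoding vector by a nonzero one, and rescale so that all $a_i,b_i$ are unit vectors. None of this increases $\kappa$.

Write $a(x)=(a_i\cdot x)_i$ and $b(y)=(b_i\cdot y)_i$. Let $\mathcal A,\mathcal B\subseteq\mathbb C^P$ be the images of these maps. Each contains a nowhere-zero vector. We use three facts.

**(F1)** For $x\ne0$, the vector $a(x)$ has fewer than $K$ zeros, and likewise for $b$. This follows from (1). In particular, $\mathcal A$ and $\mathcal B$ have dimension $m$ on any set of at least $K$ coordinates.

**(F2)** $\dim\mathcal{AB}\le K$. To see this, take a maximal set $T$ such that the identity matrix is not in the span of $\{a_ib_i^{\mathsf T}:i\in T\}$. Then $|T|<K$. By maximality, every $a_jb_j^{\mathsf T}$ lies in the span of these matrices and the identity. The dimension of the span of all the $a_jb_j^{\mathsf T}$ equals $\dim\mathcal{AB}$.

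**(F3)** Suppose that $V$ contains a nowhere-zero vector and that $W$ restricts onto $\mathbb C^T$. If $W'$ is the subspace of $W$ vanishing on $T$, then $\dim VW'\le\dim VW-|T|$. Indeed, restriction maps $VW$ onto $\mathbb C^T$ and kills $VW'$.

**Step 1: a space of multipliers.** Let $\Phi_0$ be the subspace of $\mathcal A$ vanishing on $m-r$ independent coordinates. It has dimension $r$. By (F2) and (F3), $\dim\Phi_0\mathcal B\le m+2r$.

Choose $0\neq g\in\Phi_0$, restrict all spaces to the support of $g$, and put $\Phi=g^{-1}\Phi_0$. This discards fewer than $K$ coordinates and gives
$$1\in\Phi,\qquad\dim\Phi=r,\qquad\dim\Phi\mathcal B\le m+2r.$$
Every nonzero element of $\Phi$ has fewer than $K$ zeros.

**Step 2: high powers of the multipliers.** Let $(V,W)$ be $(\mathcal A,\mathcal B)$ or $(\mathcal B,\mathcal A)$, restricted to the current coordinates. Suppose that $1\in Q$ and $\dim QW\le m+e$. We claim that for $1\le\ell\le m$ and $j\ge1$, after discarding fewer than $K$ further coordinates,
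$$\dim Q^jV\le(1+e/\ell)^j(m+\ell+r).\tag{8}$$

Let $\Psi$ be the subspace of $W$ vanishing on $m-\ell$ independent coordinates. Then $\dim\Psi=\ell$. By (F2) and (F3), $\dim Q\Psi\le\ell+e$ and $\dim V\Psi\le m+\ell+r$. Lemma 7 gives a nonzero $Z\subseteq\Psi$ for which $\dim Q^jZV$ is at most the right side of (8). Choose $0\ne z\in Z$. The restriction of $Q^jV$ to the support of $z$ is isomorphic to $zQ^jV\subseteq Q^jZV$. By (F1), $z$ has fewer than $K$ zeros, which proves the claim.

First apply (8) with $V=\mathcal A$, $Q=\Phi$, $e=2r$, $\ell=\lceil\eta^2m\rceil$ and $j=L$:
$$\dim\Phi^L\mathcal A\le\exp(2\eta^2)(1+3\eta^2)m\le(1+6\eta^2)m .$$
Then apply it with $V=\mathcal B$, $Q=\Phi^L$, $e=6\eta^2m$, $\ell=\lceil\eta m\rceil$ and $j=1$:
$$\dim\Phi^L\mathcal B\le(1+6\eta)(1+3\eta)m\le1.01\,m .$$

Let $U$ be the remaining set of coordinates, so that $|U|\ge P-3K$. From now on all spaces are restricted to $U$. Lemma 8 gives $\mathcal A_0\subseteq\mathcal A$ and $\mathcal B_0\subseteq\mathcal B$, each of codimension at most $m/100$, with
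$$\Phi^L\mathcal A_0\mathcal B_0\subseteq\mathcal{AB}.\tag{9}$$

All decoders supported in $U$ define the same linear functional $\tau$ on $\mathcal{AB}$, determined by $\tau(a(x)b(y))=x\cdot y$. By the definition of $\kappa$,
$$|\tau(w)|\le\kappa\max_{i\in S}|w_i|\qquad(w\in\mathcal{AB},\ S\subseteq U,\ |S|=K).\tag{10}$$

**Step 3: peak functions.** Apply Lemma 9 to $\Phi$, obtaining $\mu_i,p_i,f_\xi$. Apply it to $\mathcal A_0$, obtaining $\mu_i',p_i',f'_\xi$. Both conclusions hold on a common set of at least $P-5K\ge85m$ coordinates.

Order these coordinates by $\theta_i=\mu_i^L\mu_i'$. We obtain disjoint sets $J,J'$ of size $40m$ and a number $\theta>0$ with $\theta_i\ge\theta$ on $J$ and $\theta_i\le\theta$ on $J'$. For $i\in J$, define
$$u_i=(f_{p_i})^L\,f'_{p'_i}\in\Phi^L\mathcal A_0 .$$
For $j\in J\cup J'$, its value is $u_i(j)=\theta_j\langle p_i,p_j\rangle^L\langle p_i',p_j'\rangle$.

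Fix $i\in J$. Since $\sum_{j\in J'}|\langle p_i,p_j\rangle|^2\le200m/r$, at least $20m\ge K$ indices $j\in J'$ satisfy $|\langle p_i,p_j\rangle|^2\le10/r$. At these indices $|u_i(j)|\le\theta(10/r)^{L/2}$. Now (9) and (10) give
$$|\tau(u_i\,b(y))|\le\kappa\,\theta\,(10/r)^{L/2}\|y\|_2\qquad\text{whenever }b(y)\in\mathcal B_0.\tag{11}$$

**Step 4: a combination of peaks is an encoded input.** Define the Hermitian $J\times J$ matrix
$$\Gamma_{ji}=\langle p_i,p_j\rangle^L\langle p_i',p_j'\rangle .$$
Its trace is $40m$. By Lemma 9 for $\mathcal A_0$,
$$\operatorname{tr}\Gamma^2\le40m\cdot\frac{200m}{0.99m}\le8100m .$$
The eigenvalues that are at least $1/2$ have sum at least $20m$. By Cauchy–Schwarz, there are at least $(20m)^2/(8100m)>m/25$ of them. Let $\mathcal E$ be the span of their eigenvectors.

The complex subspace $\mathcal A_1=\{a(x):b(\bar x)\in\mathcal B_0\}$ has dimension at least $0.99m$. So its codimension in $\Phi^L\mathcal A$ is at most $m/50<\dim\mathcal E$. Hence there are a unit vector $\gamma\in\mathcal E$ and $x\in\mathbb C^m$ with
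$$\sum_{i\in J}\gamma_iu_i=a(x),\qquad b(\bar x)\in\mathcal B_0 .$$
Since $\|\Gamma\gamma\|_2\ge1/2$,
$$\|x\|_2\ge\max_{j\in J}|a_j\cdot x|=\max_{j\in J}\theta_j|(\Gamma\gamma)_j|\ge\frac\theta{2\sqrt{40m}} .$$
On the other hand, (11) gives
$$\|x\|_2^2=\tau\big(a(x)b(\bar x)\big)=\sum_{i\in J}\gamma_i\,\tau\big(u_i\,b(\bar x)\big)\le\sqrt{40m}\;\kappa\,\theta\,(10/r)^{L/2}\|x\|_2 .$$
Together these imply $\kappa\ge(r/10)^{L/2}/(80m)$. Since $r\ge100$, we have $r/10\ge\sqrt r$, and the proposition follows. ∎

### 4.3 Shortening

The next lemma lets us remove the assumption $P\ge100m$.

**Lemma 10.** Let $K\ge2m-1$ and $1\le k\le\min(P-K,m-1)$. Then
$$\kappa_{\mathbb C}(m-k,P-2k,K-2k)\le m^2\,\kappa_{\mathbb C}(m,P,K).$$

*Proof.* Take a scheme with unit encoding vectors. Choose a set $T_1$ of $k$ workers and an $(m-k)$-dimensional space $V$ on which $a_i\cdot x=0$ for all $i\in T_1$.

At least $K$ workers lie outside $T_1$, so their vectors $b_i$ span $\mathbb C^m$. Among these vectors choose a basis $(b_j)_{j\in T}$ with the largest absolute determinant. Let $(y_j)_{j\in T}$ be the dual basis. By Cramer's rule, $|b_i\cdot y_j|\le1$ for all $i\notin T_1$.

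The functionals $x\mapsto x\cdot y_j$ span the dual of $V$. Among them choose a basis with the largest absolute determinant, indexed by $T_0\subseteq T$. Use $\xi=(x\cdot y_l)_{l\in T_0}$ as coordinates on $V$. Cramer's rule gives $|x\cdot y_j|\le\|\xi\|_1$ for every $j\in T$. Since $x=\sum_{j\in T}(x\cdot y_j)b_j$, we obtain $\|x\|_2\le m^{3/2}\|\xi\|_2$.

For $\xi'\in\mathbb C^{T_0}$, put $y=\sum_{l\in T_0}\xi'_ly_l$. Then $x\cdot y=\xi\cdot\xi'$. The $2k$ workers in $T_1\cup(T\setminus T_0)$ return zero on all such pairs $(x,y)$. The others therefore form an $(m-k,P-2k,K-2k)$-scheme in the variables $\xi,\xi'$, with the original decoder coefficients. Their two encoding vectors have norms at most $m^{3/2}$ and $m^{1/2}$. ∎

## 5. Proof of Theorem 1

Write $\Lambda=m\log(t+2)/(t+1)$ and $\kappa=\kappa_{\mathbb F}(m,P,2m-1+t)$. The quantity $\Lambda$ decreases in $t$, and $t\le m/\delta$. Hence $\log m=O_\delta(\Lambda)$.

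**Upper bound.** Increasing the threshold of a scheme does not increase its amplification.

If $t\ge12$, put $n=2\lfloor t/12\rfloor$, so that $t/12\le n\le t/6$. Apply Theorem 2 with $d=2$ and $f(x,y)=xy$. The threshold is at most $2m-1+t$. Take $a_i=b_i$ to be row $i$ of $G$, and sum the rows of $W$ to obtain a decoder. Then
$$\kappa\le4m(1+\log m)^2\,n^{CP/n},$$
so $\log\kappa=O_\delta(\Lambda)$.

If $t<12$, use ordinary Lagrange coding, with the inputs at $m$ Chebyshev points and the workers at the points $i/P$. The threshold is $2m-1$. By (6), $\kappa\le m(1+\log m)^2\,60^P$. Again $\log\kappa=O_\delta(m)=O_\delta(\Lambda)$.

**Lower bound.** If $m<200/\delta$ or $t>\delta m/2$, then $\Lambda=O_\delta(\log m)$, and (2) suffices.

Otherwise $s=P-(2m-1+t)\ge\delta m/2$. Put $m'=\lfloor\delta m/200\rfloor\ge\delta m/400$. Lemma 10 preserves both $s$ and $t$, and at most $\lceil2/\delta\rceil$ applications of it reduce $m$ to $m'$. The shortened scheme has at least $s\ge100m'$ workers. Proposition 6 gives
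$$\log\kappa\ge\frac14\Big\lfloor\frac{10^{-12}m'}{t+100}\Big\rfloor\log(t+100)-O_\delta(\log m)\ge c'_\delta\Lambda-C'_\delta\log m .$$
By (2), $\log m\le\log\kappa$. Hence $\log\kappa\ge c'_\delta\Lambda/(1+C'_\delta)$. ∎

## 6. Scope

The results are asymptotic and the constants are not optimized. We make no claim about performance at small $P$.

The converse covers all exact linear schemes in which each worker computes one product. It does not cover approximate schemes such as those of [8]. It also depends on the multiplicative structure, through (F2). In particular, it does not settle the Balan–Wang conjecture [21] that real $(2m-1)\times m$ matrices always have an exponentially ill-conditioned square row submatrix. See [22] for the Gaussian case.
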